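\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\KV}{K_0(\Var_\C)}

\title[A Second Obstruction to Piecewise Isomorphism]{A Second Obstruction to Piecewise Isomorphism and $K$-Equivalent Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the motivic invariant of Lin and Shinder is not the only obstruction to extending a birational map to a piecewise isomorphism. For every $n \geq 8$, we construct Cremona transformations of $\PP^n$ whose exceptional divisors are birational to those of the inverse, but whose exceptional loci are not piecewise isomorphic. It follows that motivic invariants do not generate all relations in the associated graded ring of the Grothendieck ring of varieties. In dimension at most four, we show that the Euler characteristic is the only further obstruction. In particular, $K$-equivalent fourfolds are piecewise isomorphic, which answers a question of Ivorra and Sebag in that dimension.
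\end{abstract}

\maketitle

\section{Introduction}

We work over the complex numbers. Two varieties are piecewise isomorphic if they admit finite partitions into locally closed subvarieties which are isomorphic in pairs. Such varieties have the same class in the Grothendieck ring $\KV$.

A birational map $\phi: X \dashrightarrow X'$ restricts to an isomorphism $U \rightarrow U'$ of dense open subsets. We say that $\phi$ \emph{extends to a piecewise isomorphism} if, for some choice of $U$, the complements $X - U$ and $X' - U'$ are piecewise isomorphic. When $X = X'$, the two complements have the same class in $\KV$. Gromov \cite{gromov} asked how far they can be from birational, and Larsen and Lunts \cite{larsenlunts} asked whether equality of classes always comes from a piecewise isomorphism.

Lamy and Sebag \cite{lamysebag} proved that the birational self-maps of many threefolds, including $\PP^3$, do extend. On the other hand, Borisov \cite{borisov} answered the question of Larsen and Lunts in the negative. Zakharevich \cite{zakharevich} organized the obstructions into a spectral sequence, in which self-maps that do not extend give rise to differentials.

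The first of these obstructions was studied by Lin and Shinder \cite{linshinder}. Let $\Z[\Bir_d]$ be the free abelian group on birational classes of irreducible varieties of dimension $d$. If $\dim X = n$, their motivic invariant is
\begin{align*}
    c(\phi) = \sum_{D' \subset X'-U'} [D'] - \sum_{D \subset X-U} [D] \in \Z[\Bir_{n-1}],
\end{align*}
where the sums run over the components of dimension $n-1$. They showed that $c$ is nonzero on the Cremona group $\Bir(\PP^n)$ for $n \geq 4$, and later \cite{linshinder2} that it vanishes on all birational self-maps of threefolds.

If $c(\phi) = 0$, one can match the exceptional divisors of $\phi$ with those of $\phi^{-1}$, and only a locus of codimension two is left over. This raises the question of whether $c$ is the only obstruction for self-maps. Our main result is that it is not.

\begin{thm}\label{intro cremona}
For every $n \geq 8$, there is a Cremona transformation $\psi \in \Bir(\PP^n)$ with $c(\psi) = 0$ which does not extend to a piecewise isomorphism.

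In fact, there is a surjective homomorphism from the kernel of $c$ in $\Bir(\PP^n)$ onto a free abelian group of continuum rank, which vanishes on every transformation that extends.
\end{thm}

The obstruction we use records the centers of a weak factorization of $\psi$, rather than the exceptional divisors above them. It is well defined by a structure theorem of Burke \cite{burke} for the Grothendieck ring graded by dimension. Passing from a center of codimension two to its exceptional divisor multiplies its birational class by $\PP^1$. We construct transformations for which this loses information, by combining a link between genus one curves from \cite{linshinder} with the stably rational, irrational threefolds of \cite{bcss}.

We now describe a consequence for the Grothendieck ring, and a positive result in low dimensions.

\subsection{The Dimension Filtration}
Filter $\KV$ by dimension. For each $q$ there is a surjection
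\begin{align*}
    \Z[\Bir_q] \rightarrow \gr_q \KV.
\end{align*}
Its kernel contains $c(\phi)$ for every birational self-map $\phi$ of an irreducible variety of dimension $q+1$. These are the relations imposed by the first differential in the spectral sequence of \cite{zakharevich}.

\begin{thm}\label{intro filtration}
For some $q \leq 6$, the kernel of $\Z[\Bir_q] \rightarrow \gr_q \KV$ is not generated by motivic invariants of birational self-maps.
\end{thm}

In other words, this spectral sequence does not degenerate at its second page.

\subsection{$K$-Equivalence}
No such phenomenon occurs for birational maps of fourfolds. We write $\chi$ for the topological Euler characteristic.

\begin{thm}\label{intro low}
Let $\phi: X \dashrightarrow X'$ be a birational map of smooth projective varieties of dimension at most four. Then $\phi$ extends to a piecewise isomorphism if and only if $c(\phi) = 0$ and $\chi(X) = \chi(X')$.
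\end{thm}

Recall that $\phi$ is a $K$-equivalence if the two relative canonical divisors agree on a common resolution. A birational map of Calabi--Yau manifolds is an example. Ivorra and Sebag \cite{ivorrasebag} asked whether $K$-equivalent varieties are piecewise isomorphic.

\begin{cor}\label{intro K}
$K$-equivalent smooth projective varieties of dimension at most four are piecewise isomorphic. In particular, they have the same class in $\KV$.
\end{cor}

Our answer to their question is only partial: we prove nothing about $K$-equivalences in dimension five or more. We also do not decide whether Theorem \ref{intro cremona} holds for $n = 5,6,7$.

\section{Invariants of Birational Maps}

\subsection{Preliminaries}
Varieties are reduced and separated, and may be reducible. Smooth projective varieties are assumed connected.

Let $K_d$ be the abelian group generated by classes $[X]_d$ of varieties of dimension at most $d$, subject to the scissor relations among such varieties. The sum $K = \bigoplus_{d \geq 0} K_d$ is a graded ring, introduced in \cite{nicaiseottem}. We abbreviate $[X]_{\dim X}$ to $[X]$, and we set
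\begin{align*}
    \tau = [\Spec \C]_1, \hspace{.5cm} \LL = [\mathbb{A}^1]_1.
\end{align*}
Then $K/(\tau - 1) = \KV$ and $K_d / \tau K_{d-1} = \Z[\Bir_d]$. We denote by $\overline{\alpha}$ the image of $\alpha \in K_d$ in $\Z[\Bir_d]$. The Euler characteristic is a ring homomorphism $\chi: K \rightarrow \Z$ with $\chi(\tau) = \chi(\LL) = 1$.

Let $P \subset K$ be the graded subring spanned by the classes $[X]$ of smooth proper varieties. It contains $\tau + \LL = [\PP^1]$ and $\tau \LL = [\PP^1 \times \PP^1] - [\PP^2]$.

\begin{thm}[{\cite[Theorem $1.1$]{burke}}]\label{free}
The ring $K$ is a free $P$-module with basis $1, \tau$.
\end{thm}

Since $\LL = [\PP^1] - \tau$, it follows that multiplication by $\LL$ is injective on $P$.

We will repeatedly use the following consequence of the existence and birational uniqueness of the maximal rationally connected (MRC) quotient; see \cite[Section IV.$5$]{kollar}.

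\begin{lem}\label{mrc}
Let $Y$ and $Z$ be irreducible varieties of the same dimension, with $Y$ not uniruled. Let $X_1$ and $X_2$ be rationally connected smooth projective varieties. If $X_1 \times Y$ is birational to $X_2 \times Z$, then $Y$ is birational to $Z$ and $X_1$ is birational to $X_2$.
\end{lem}

\begin{proof}
The MRC quotient of $X_1 \times Y$ is $Y$, and that of $X_2 \times Z$ is the MRC quotient of $Z$. As $\dim Y = \dim Z$, the latter is $Z$ itself. Hence the given map covers a birational map $Y \dashrightarrow Z$. Its restriction to a general fiber is a birational map $X_1 \dashrightarrow X_2$.
\end{proof}

\subsection{Exceptional Loci}
Let $\phi: X \dashrightarrow X'$ be a birational map of irreducible varieties of dimension $n$, restricting to an isomorphism $U \rightarrow U'$. Following \cite{linshinder}, set
\begin{align*}
    \tilde{c}(\phi) = [X' - U']_{n-1} - [X - U]_{n-1} \in K_{n-1}.
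\end{align*}
Shrinking $U$ does not change this class, so it depends only on $\phi$ and is additive under composition. In particular, $\tilde{c}$ is a homomorphism on $\Bir(X)$, and it is unchanged under conjugation by a birational map to another variety. By construction,
\begin{align*}
    \tau \cdot \tilde{c}(\phi) = [X'] - [X], \hspace{.5cm} \overline{\tilde{c}(\phi)} = c(\phi).
\end{align*}
If $\phi$ extends to a piecewise isomorphism, then $\tilde{c}(\phi) = 0$.

The next lemma is due to Zakharevich \cite{zakharevich}; see also \cite{linshinder}. We include the short argument.

\begin{lem}\label{kernel}
The kernel of $\tau: K_{n-1} \rightarrow K_n$ is generated by the classes $\tilde{c}(\phi)$, for $\phi$ a birational self-map of a smooth projective variety of dimension $n$.
\end{lem}

\begin{proof}
Let $I$ be the subgroup generated by these classes; it is killed by $\tau$. Fix a smooth projective representative of each birational class of dimension $n$. Given a variety $X$ with $n$-dimensional components $X_1, \ldots, X_r$, let $W_1, \ldots, W_r$ be their representatives. Choose disjoint nonempty open subsets $U_i$ of $X$ with $U_i \subset X_i$, together with isomorphisms onto open subsets $U_i' \subset W_i$. Put
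\begin{align*}
    \rho(X) = \Big[X - \bigcup_i U_i\Big]_{n-1} - \sum_i [W_i - U_i']_{n-1} \in K_{n-1}/I.
\end{align*}
Shrinking the $U_i$ has no effect, and changing the isomorphisms changes the right side by elements of $I$. For a closed subvariety $Z \subset X$, we may take each $U_i$ inside $Z$ or disjoint from $Z$, so $\rho$ respects the scissor relations. The composition $\rho \circ \tau$ is the quotient map $K_{n-1} \rightarrow K_{n-1}/I$, which proves the lemma.
\end{proof}

\subsection{Centers}
That $\tilde{c}$ takes values in $\LL P$ on Cremona groups was observed in \cite{burke}. We record the form of this observation that we need.

\begin{prop}\label{b}
Let $\phi: X \dashrightarrow X'$ be a birational map of smooth projective varieties of dimension $n$. There is a unique class $b(\phi) \in P_{n-2}$ with $\tilde{c}(\phi) = \LL \cdot b(\phi)$. It has the following properties.
\begin{enumerate}
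    \item It is additive under composition.
    \item $c(\phi) = [\PP^1] \cdot \overline{b(\phi)}$.
    \item $b(\id_W \times \phi) = [W] \cdot b(\phi)$ for every smooth projective variety $W$.
    \item $\chi(b(\phi)) = \chi(X') - \chi(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $X'$ is the blow-up of $X$ along a smooth connected center $Z$ of codimension $k \geq 2$. Then
\begin{align*}
    \tilde{c}(\phi) = [\PP^{k-1}] \cdot [Z] - \tau^{k-1} \cdot [Z] = \LL \cdot [\PP^{k-2} \times Z].
\end{align*}
Existence in general follows from the weak factorization theorem \cite{akmw} and additivity of $\tilde{c}$. Uniqueness follows from Theorem \ref{free}. The four properties then follow from the corresponding identities for $\tilde{c}$.
\end{proof}

Thus $\overline{b(\phi)} \in \Z[\Bir_{n-2}]$ vanishes whenever $\phi$ extends to a piecewise isomorphism. It determines $c(\phi)$, and $c(\phi)$ determines a part of it.

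\begin{lem}\label{coefficient}
Let $Y$ be an irreducible variety of dimension $n-2$ which is not uniruled. The coefficient of $[Y]$ in $\overline{b(\phi)}$ equals the coefficient of $[Y \times \PP^1]$ in $c(\phi)$.
\end{lem}

\begin{proof}
Combine Proposition \ref{b}(2) with Lemma \ref{mrc}.
\end{proof}

\section{Cremona Transformations}

We first need Cremona transformations in every dimension $m \geq 4$ which have a center of dimension $m-2$ that is not uniruled. We obtain them by twisting the link of \cite{linshinder} along a cyclic cover. Related elliptic fibrations are used in \cite{linshinder2}.

\subsection{Elliptic Quintics}
Let $G = \Z/5$ act on $\PP^4$ by $x_i \mapsto \zeta^i x_i$, where $\zeta$ is a primitive fifth root of unity and indices are taken modulo $5$. For all but finitely many $a \in \C^\times$, the quadrics
\begin{align*}
    q_i = x_i^2 + a x_{i+2} x_{i+3} - a^{-1} x_{i+1} x_{i+4}
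\end{align*}
generate the ideal of an elliptic normal quintic $E$. The generator of $G$ acts on $E$ as translation by a point $\epsilon$ of order five, and the $j$-invariant of $E$ is a nonconstant function of $a$; see \cite[Chapter IV]{hulek}. We assume $j(E) \neq 0, 1728$.

The quadric $Q = (q_0 = 0)$ is smooth and $G$-invariant. Consider the two equivariant maps
\begin{align*}
    f = (q_1: q_2: q_3: q_4): Q \dashrightarrow \PP^3, \hspace{.5cm} g = (x_0: x_2: x_3: x_4): Q \dashrightarrow \PP^3.
\end{align*}
In each case $G$ acts on the four coordinates through four distinct characters. Any two sets of four characters of $G$ differ by a twist, so we may identify the two targets equivariantly.

The map $g$ is the projection from a point of $Q$, so it is birational. The exceptional divisor of $g$ is a quadric cone, and that of $g^{-1}$ is a plane.

The map $f$ is a classical link; see \cite[Section $3$]{linshinder}. It is birational, and factors as the blow-up of $E$ followed by the inverse of the blow-up of a smooth curve $E' \subset \PP^3$. The curves contracted by the second step are the strict transforms of the secant lines of $E$ contained in $Q$.

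\begin{lem}\label{pic}
There is an isomorphism $E' \cong E$ under which the generator of $G$ acts as translation by $2\epsilon$.
\end{lem}

\begin{proof}
Sending a secant line to the class of its intersection with $E$ gives an equivariant morphism $E' \rightarrow \Pic^2(E)$. The secant lines in a given class are the rulings of a smooth cubic scroll $\Sigma$, on which $E$ is an anticanonical curve. The smooth quadric $Q$ contains no surface of odd degree, so $Q \cap \Sigma$ is a divisor on $\Sigma$. Its class is that of $E$ plus one ruling. Hence exactly one ruling lies in $Q$, and our morphism is an isomorphism. Translation by $\epsilon$ acts on $\Pic^2(E)$ as translation by $2 \epsilon$.
\end{proof}

\subsection{Twisting}
Fix $s \geq 1$ and an integer $e$ with $4e > s+1$. Choose a smooth hypersurface $D \subset \PP^s$ of degree $5e$ which is preserved by no nontrivial automorphism of $\PP^s$. A general hypersurface will do. Let $B \rightarrow \PP^s$ be the cyclic $G$-cover branched along $D$. Its canonical class is the pullback of $K_{\PP^s} + \frac{4}{5} D$, hence is ample.

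For a projective $G$-variety $W$, write $W_B = (W \times B)/G$. Set
\begin{align*}
    Y = E_B, \hspace{.5cm} Y' = E'_B.
\end{align*}
These are \'etale quotients of $E \times B$. So they are smooth projective varieties of dimension $s+1$ which are not uniruled.

\begin{lem}\label{not birational}
The varieties $Y$ and $Y'$ are not birational. Moreover, the birational class of either one determines $E$.
\end{lem}

\begin{proof}
Translations act trivially on pluricanonical forms of $E$. Hence the canonical ring of $Y$ is the ring of $G$-invariants in the canonical ring of $B$, and the Iitaka fibration of $Y$ is the projection $Y \rightarrow B/G = \PP^s$. Its general fiber is $E$. The same holds for $Y'$, which proves the second assertion.

Let $F = \C(\PP^s)$. The generic fibers $C$ and $C'$ of the two fibrations are torsors under $E_F$. By Lemma \ref{pic}, their classes in $H^1(F, E)$ have the form $\eta$ and $2\eta$, with $5 \eta = 0$.

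Consider the fraction field of the strict henselization of $\PP^s$ at the generic point of a prime divisor. If the divisor is not $D$, then the cover $B$ splits over this field, so $C$ and $C'$ have points over it. If the divisor is $D$, they have none. Indeed, a point would give an equivariant map to $E$ from the spectrum of a discrete valuation ring on whose residue field $G$ acts trivially. This is impossible, since $G$ acts freely on $E$. In particular, $\eta$ has order five.

A birational map $Y \dashrightarrow Y'$ induces an isomorphism of canonical rings, and so covers an automorphism of $\PP^s$. By the previous paragraph, this automorphism preserves $D$, so it is the identity. Then $C \cong C'$ as curves over $F$. As the only automorphisms of the elliptic curve $E$ are $\pm 1$, this forces $2 \eta = \pm \eta$, a contradiction.
\end{proof}

\begin{prop}\label{phi}
Let $m = s+3$. There is a transformation $\phi_E \in \Bir(\PP^m)$ such that
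\begin{align*}
    \overline{b(\phi_E)} = [Y] - [Y'] + (\text{an integral combination of uniruled classes}).
\end{align*}
\end{prop}

\begin{proof}
The equivariant self-map $f \circ g^{-1}$ of $\PP^3$ induces a birational self-map $f_B \circ g_B^{-1}$ of $(\PP^3)_B$. The action on $\PP^3$ is linear, so the generic fiber of $(\PP^3)_B \rightarrow \PP^s$ is a projective space by Hilbert's Theorem $90$. Thus $(\PP^3)_B$ is rational. Let $\phi_E$ be a conjugate of $f_B \circ g_B^{-1}$ in $\Bir(\PP^m)$. Then
\begin{align*}
    c(\phi_E) = c(f_B) - c(g_B).
\end{align*}

If an equivariant birational map is an isomorphism away from invariant closed subsets $Z$ and $Z'$, then its twist is an isomorphism away from $Z_B$ and $Z'_B$. So we may compute each term by twisting the exceptional divisors described above.

For $f$, these divisors are equivariantly birational to the projectivized normal bundles of $E$ and $E'$. Since $G$ acts freely on $E \times B$, the normal bundles descend to $Y$ and $Y'$. Therefore
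\begin{align*}
    c(f_B) = [Y \times \PP^1] - [Y' \times \PP^1].
\end{align*}
For $g$, the twisted divisors are fibered over $\PP^s$ in rational surfaces. Their MRC quotients have dimension at most $s$, so neither is birational to the product of $\PP^1$ with a non-uniruled variety of dimension $s+1$. We conclude by Lemma \ref{coefficient}.
\end{proof}

\subsection{Failure of Cancellation}
Our second ingredient is the following.

\begin{thm}[\cite{bcss}, \cite{shepherdbarron}]\label{stably rational}
There is an irrational smooth projective threefold $X_0$ such that $X_0 \times \PP^2$ is rational.
\end{thm}

The threefolds were constructed in \cite{bcss}, with $\PP^3$ in place of $\PP^2$; the improvement is from \cite{shepherdbarron}. Set $X = X_0$ if $X_0 \times \PP^1$ is rational, and $X = X_0 \times \PP^1$ otherwise. In both cases $X$ is an irrational, rationally connected variety of dimension $d \in \{3,4\}$, and $X \times \PP^1$ is rational.

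\begin{thm}[cf. Theorem \ref{intro cremona}]\label{cremona}
Let $n \geq 8$. The image of the kernel of $c$ under the homomorphism
\begin{align*}
    \overline{b}: \Bir(\PP^n) \rightarrow \Z[\Bir_{n-2}]
\end{align*}
is a free abelian group of continuum rank.
\end{thm}

\begin{proof}
Put $m = n - d \geq 4$, and let $\phi_E \in \Bir(\PP^m)$ be as in Proposition \ref{phi}. Both $X \times \PP^m$ and $\PP^d \times \PP^m$ are rational. Choose conjugates $\psi_1, \psi_2 \in \Bir(\PP^n)$ of $\id_X \times \phi_E$ and $\id_{\PP^d} \times \phi_E$, respectively, and set
\begin{align*}
    \psi_E = \psi_1 \circ \psi_2^{-1}.
\end{align*}
By Proposition \ref{b},
\begin{align*}
    b(\psi_E) = \big( [X] - [\PP^d] \big) \cdot b(\phi_E).
\end{align*}

\textit{Step 1:} We show $c(\psi_E) = 0$. The varieties $X \times \PP^1$ and $\PP^d \times \PP^1$ are birational, so
\begin{align*}
    c(\psi_E) = \big( [X \times \PP^1] - [\PP^d \times \PP^1] \big) \cdot \overline{b(\phi_E)} = 0.
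\end{align*}

\textit{Step 2:} We show that $[X \times Y]$ has coefficient one in $\overline{b(\psi_E)}$. This class is a combination of terms $[X \times Z] - [\PP^d \times Z]$, where $Z$ runs over the classes appearing in $\overline{b(\phi_E)}$. By Lemma \ref{mrc}, the variety $\PP^d \times Z$ is never birational to $X \times Y$, because $X$ is irrational. By the same lemma, $X \times Z$ is birational to $X \times Y$ only if $Z$ is birational to $Y$. Finally, $[Y]$ has coefficient one in $\overline{b(\phi_E)}$, by Proposition \ref{phi} and Lemma \ref{not birational}.

\textit{Step 3:} We vary the curve. Let $E_1$ be another of our elliptic quintics, not isomorphic to $E$. By Lemma \ref{not birational}, the class $[Y]$ does not appear in $\overline{b(\phi_{E_1})}$. The argument of Step $2$ shows that $[X \times Y]$ does not appear in $\overline{b(\psi_{E_1})}$. So the classes $\overline{b(\psi_E)}$ are linearly independent as $E$ runs over continuum many isomorphism classes.

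The image in question is free, being a subgroup of a free abelian group, and its cardinality is at most that of $\Bir(\PP^n)$. The result follows.
\end{proof}

As $\overline{b}$ vanishes on every transformation that extends to a piecewise isomorphism, this proves Theorem \ref{intro cremona}. Note that $\tilde{c}(\psi_E) \neq 0$. Thus, whenever $\psi_E$ restricts to an isomorphism $U \rightarrow U'$, the complements of $U$ and $U'$ have birational top-dimensional components, but are not piecewise isomorphic.

\subsection{The Dimension Filtration}

\begin{cor}\label{tau squared}
There is a class $\alpha \in K_6$ with $\tau \alpha \neq 0$ and $\tau^2 \alpha = 0$.
\end{cor}

\begin{proof}
Take $n = 8$ and $\psi = \psi_E$. Since $c(\psi) = 0$, we can write $\tilde{c}(\psi) = \tau \alpha$ with $\alpha \in K_6$. This class is nonzero, and it is killed by $\tau$ because $\psi$ is a self-map.
\end{proof}

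\begin{proof}[Proof of Theorem \ref{intro filtration}]
Suppose that for all $q \leq 6$ the kernel of $\Z[\Bir_q] \rightarrow \gr_q \KV$ is generated by motivic invariants of self-maps. We claim that, for $q \leq 6$, any $\alpha \in K_q$ with zero image in $\KV$ satisfies $\tau \alpha = 0$. This contradicts Corollary \ref{tau squared}.

We induct on $q$, starting from $K_{-1} = 0$. The class $\overline{\alpha}$ vanishes in $\gr_q \KV$, so $\overline{\alpha} = \sum_i c(\phi_i)$ for some birational self-maps $\phi_i$ in dimension $q+1$. Hence
\begin{align*}
    \alpha = \sum_i \tilde{c}(\phi_i) + \tau \alpha'
\end{align*}
for some $\alpha' \in K_{q-1}$. Each $\tilde{c}(\phi_i)$ is killed by $\tau$, so $\alpha'$ also has zero image in $\KV$. By induction $\tau \alpha' = 0$, and therefore $\tau \alpha = 0$.
\end{proof}

\section{Dimension at Most Four}

\subsection{Vanishing of the Second Obstruction}

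\begin{prop}\label{b vanishes}
Let $\phi: X \dashrightarrow X'$ be a birational map of smooth projective varieties of dimension $n \leq 4$ with $\chi(X) = \chi(X')$. If $n \geq 3$, assume also that $c(\phi) = 0$. Then $\tilde{c}(\phi) = 0$.
\end{prop}

\begin{proof}
We show that $b(\phi) = 0$. Note that $\chi(b(\phi)) = 0$, by Proposition \ref{b}(4). This settles the case $n \leq 2$, as $P_0 = \Z$ and $P$ vanishes in negative degrees.

Now let $n = 3$ or $4$. The birational class of a curve or surface $Z$ is determined by that of $Z \times \PP^1$. If $Z$ is not uniruled, this is Lemma \ref{mrc}. Otherwise $Z$ is birational to the product of its MRC quotient with a projective space. Hence Proposition \ref{b}(2) gives $\overline{b(\phi)} = 0$.

If $n = 3$, we are done, since birational smooth projective curves are isomorphic. If $n = 4$, then $b(\phi)$ is a sum of differences $[S] - [S']$ of birational smooth projective surfaces. Two such surfaces are related by blow-ups of points, each of which changes the class by $\tau \LL$. So $b(\phi)$ is an integer multiple of $\tau \LL$, and this integer is $\chi(b(\phi)) = 0$.
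\end{proof}

To pass from an equality of classes to a piecewise isomorphism, we use the following theorem of Lin and Shinder.

\begin{thm}[\cite{linshinder2}]\label{threefolds}
If $\phi$ is a birational self-map of a complex threefold, then $c(\phi) = 0$.
\end{thm}

\begin{cor}\label{cancellation}
Let $d \leq 3$, and let $Z$ and $Z'$ be varieties of dimension at most $d$. If $[Z]_d = [Z']_d$, then $Z$ and $Z'$ are piecewise isomorphic.
\end{cor}

\begin{proof}
By Proposition \ref{b vanishes} and Theorem \ref{threefolds}, the invariant $\tilde{c}$ vanishes on birational self-maps in dimension at most three. So $\tau: K_{d-1} \rightarrow K_d$ is injective for $d \leq 3$, by Lemma \ref{kernel}.

We induct on $d$, the case $d = 0$ being clear. Equality in $\Z[\Bir_d]$ shows that the $d$-dimensional components of $Z$ and $Z'$ are birational in pairs. Remove isomorphic open subsets to obtain closed subvarieties $Z_1$ and $Z_1'$ of dimension at most $d-1$. The class $[Z_1]_{d-1} - [Z_1']_{d-1}$ is killed by $\tau$, hence is zero. By induction, $Z_1$ and $Z_1'$ are piecewise isomorphic.
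\end{proof}

\begin{proof}[Proof of Theorem \ref{intro low}]
The two conditions are clearly necessary. If they hold, then $\tilde{c}(\phi) = 0$ by Proposition \ref{b vanishes}. Apply Corollary \ref{cancellation} to $X - U$ and $X' - U'$.
\end{proof}

In particular, a birational self-map of a smooth projective fourfold extends to a piecewise isomorphism exactly when its motivic invariant vanishes.

\subsection{$K$-Equivalence}

\begin{proof}[Proof of Corollary \ref{intro K}]
Let $\phi: X \dashrightarrow X'$ be a $K$-equivalence, with common resolution $W$. As $X$ and $X'$ are smooth, the exceptional divisors of $W$ over each of them form the support of the corresponding relative canonical divisor. These supports agree, so $\phi$ is an isomorphism in codimension one and $c(\phi) = 0$. Moreover, $K$-equivalent varieties have the same Betti numbers by \cite{wang}, so $\chi(X) = \chi(X')$. We conclude by Theorem \ref{intro low}.
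\end{proof}

\begin{rmk}
For a $K$-equivalence $\phi$ of any dimension $n$, the same argument gives $[\PP^1] \cdot \overline{b(\phi)} = 0$. The proof of Proposition \ref{b vanishes} stops at $n = 4$ because it cancels this factor of $\PP^1$. Theorem \ref{cremona} shows that the factor cannot be cancelled for general birational maps. We do not know whether $\overline{b(\phi)}$ can be nonzero for a $K$-equivalence.
\end{rmk}

\end{document}
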